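\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[english]{babel}
\def\a{\alpha}
\def\b{\beta}
\def\e{\varepsilon}
\def\l{\lambda}
\def\R{{\mathbb R}}
\def\bs{~\hfill\rule{7pt}{7pt}}

\DeclareMathOperator{\aff}{aff}
\DeclareMathOperator{\dir}{dir}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\ri}{relint}

\newtheorem{Th}{Theorem}
\newtheorem{Pro}{Proposition}
\newtheorem{De}{Definition}
\newtheorem{Le}{Lemma}

\begin{document}

\title{Keller's problem for arbitrary convex bodies}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle {\small
\begin{quote}
\noindent{\bf Abstract.}
In every tiling of $\R^n$, $n\le7$, by translates of a convex body, some two tiles have a whole facet in common. The bound $7$ is best possible.
This extends the solution of Keller's problem from cubes to all convex bodies. The proof rests on a periodicity property of certain faces, which holds in every dimension.
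\medskip
\end{quote}
}

\medskip

A convex body that tiles space by translations always has a face-to-face tiling \cite{V}, \cite{McM}. It may have many other tilings, in which neighbours are displaced against each other.
Minkowski \cite{Mi} conjectured for lattice tilings by cubes, and Keller \cite{Ke} for all tilings by translates of a cube, that some pair of neighbours must still fit exactly.
Both conjectures are now decided, the second one after ninety years of work (see \cite{BHMN}).

We study the same question without restricting the shape of the tile.

{\bf Problem 1.} For which $n$ does every tiling of $\R^n$ by translates of a convex body contain two tiles with a common facet?

We shall see that this holds exactly for $n\le7$. First we fix the terminology and recall what is known.

\section{Preliminaries}\label{S1}

A {\it convex body} is a compact convex subset of $\R^n$ with nonempty interior. For a convex set $E$ we write $\aff E$ for its affine hull, $\dir E$ for the linear subspace parallel to $\aff E$,
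and $\ri E$ for its relative interior. Two convex sets with the same affine hull {\it overlap} if their relative interiors meet.

Let $A$ be a convex body. A set $X\subset\R^n$ is a {\it packing set} for $A$ if no two of the {\it tiles} $A+x$, $x\in X$, overlap. Such a set is locally finite.
It is a {\it tiling set} if in addition $A+X=\R^n$.

Faces of a polytope of codimension one and two are called {\it facets} and {\it ridges}. If $X$ is a packing set for a polytope $A$, and $E$ is a face of $A$, then
\begin{equation}\label{dis}
\ri(E+x)\cap\ri(E+x')=\emptyset\qquad\mbox{for}\quad x,x'\in X,\ x\ne x'.
\end{equation}
Indeed, at a common point the two tiles would have the same tangent cone.

Suppose that finitely many packings by polytopes are given. A point $z$ of a flat $M$ is {\it generic} if $\dir M\subset\dir E$ for every face $E$ of a tile such that $z\in E$.
Almost all points of $M$ are generic.

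We write $A=A_1\oplus A_2$ if $A=A_1+A_2$ and the subspaces $\dir A_1$, $\dir A_2$ are complementary. A body is {\it indecomposable} if it has no such representation with both summands of positive dimension.
A convex body that has a tiling set is called a {\it parallelohedron}.

\begin{Pro}\label{P1}
i) A parallelohedron $A$ is a centrally symmetric polytope with centrally symmetric facets. Hence the facet opposite to a facet $F$ has the form $F-\tau_F$.
The vectors $\tau_F$ generate a lattice $T$, which is a tiling set for $A$, and $A\cap(A+\tau_F)=F$. The projection of $A$ along any ridge is a parallelogram or a hexagon (\cite{V}, \cite{McM}).

ii) The indecomposable parallelohedra of dimensions $1$, $2$, $3$ are segments, centrally symmetric hexagons, and zonotopes of three combinatorial types:
the rhombic dodecahedron, the elongated dodecahedron and the truncated octahedron. For each of them $T$ has a basis formed by vectors $\tau_F$.
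For the last three types there is at most one direction of edges along which the projection is a parallelogram (Fedorov's list; see \cite{F}, \cite{CS}).
\end{Pro}

The vectors $\tau_F$ are the {\it facet vectors} of $A$. Two tiles $A+x$, $A+x'$ of a packing have a common facet if and only if $x-x'$ is a facet vector.
In this case we call $x$ and $x'$ {\it twins}. A packing set without twins is {\it twin-free}.

If a parallelohedron is a direct sum, then generic sections of a tiling show that the summands are parallelohedra. The facet vectors of the sum are those of the summands.

\section{Introduction, the case of cubes}\label{S2}

Minkowski's conjecture was proved by G.Haj\'os \cite{H}:
\begin{Th}\label{T1}
In any dimension, a lattice that is a tiling set for a parallelepiped contains twins.
\end{Th}

Without the lattice assumption the dimension matters:
\begin{Th}\label{T2}
Every tiling set for a parallelepiped in $\R^n$, $n\le7$, contains twins. For each $n\ge8$ the cube has a twin-free tiling set.
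\end{Th}

The case $n\le6$ is due to O.Perron \cite{P}. Counterexamples were found by J.Lagarias and P.Shor \cite{LS} for $n\ge10$, and by J.Mackey \cite{Ma} for $n\ge8$.
The case $n=7$ was completed with the help of a computer by J.Brakensiek, M.Heule, J.Mackey and D.Narv\'aez \cite{BHMN}, after reductions by A.Kisielewicz (see \cite{Ki} and the references in \cite{BHMN}).

\section{Introduction, general convex bodies}\label{S3}

Proposition \ref{P1} i) provides one tiling for each parallelohedron and says nothing about its other tilings. For $n\le3$ these can be examined by means of Fedorov's list.
R.Greenfeld and N.Lev \cite{GL} treated the parallel question for orthogonal bases of exponentials. They proved that in dimensions two and three the spectrum of a spectral convex polytope is unique up to translation, unless the polytope is a prism.

This approach soon becomes impractical. There are $52$ combinatorial types of parallelohedra in $\R^4$, and $110244$ in $\R^5$.
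The last number comes from the enumeration \cite{DGSW} and from A.Garber's proof \cite{G}, in dimension five, of Voronoi's conjecture that every parallelohedron is an affine image of the Dirichlet cell of a lattice.
There is no such list in dimensions six and seven.

Two general tools are close to ours. N.Lev and B.Liu \cite{LL} characterized multiple lattice tilings by the vanishing of signed sums, taken over all faces parallel to a flag of subspaces.
Similar sums are used in \cite{LM}. Theorem \ref{T5} below uses the fact that tiles do not overlap to get an identity for a {\bf single} face.
A.Ordine \cite{O} gave a criterion for a parallelohedron to be a direct sum in terms of its ridges. Lemma \ref{L3} below is a sufficient condition of another kind. We do not need these earlier results in the proofs.

As far as we know, Problem 1 has not been answered before. The same is true of its lattice version:
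\smallskip

{\bf Problem 2.} Does every lattice tiling of $\R^n$ by a convex body contain two tiles with a common facet?

\section{Results}\label{S4}

Together with the counterexamples in Theorem \ref{T2}, the next theorem solves Problem 1.

\begin{Th}\label{T3}
Let $1\le n\le7$. Every tiling of $\R^n$ by translates of a convex body contains two tiles with a common facet.
\end{Th}

In particular, the answer to Problem 2 is positive for $n\le7$. We do not settle Problem 2 for $n\ge8$.

The proof reduces Theorem \ref{T3} to Theorem \ref{T2}. The reduction is stated in all dimensions, and it uses neither Voronoi's conjecture nor a computer. It involves a special class of faces.

A {\it chain} is a sequence $A=E_0\supset E_1\supset\dots\supset E_k$ in which each term is a facet of the preceding one.

\begin{De}\label{D1}
Given a chain in a parallelohedron $A$, we call certain facets of $E_k$ free, and assign a vector to each of them.

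If $k=0$, every facet $F$ of $A$ is free, with vector $\tau_F$.

If $k\ge1$, a facet $G$ of $E_k$ lies in exactly one facet $\tilde G\ne E_k$ of $E_{k-1}$. We call $G$ free with vector $b$ if $\tilde G$ is free with vector $b$ (for the chain ending at $E_{k-1}$), and $G-b$ is also a facet of $E_k$.
\end{De}

The vector of a free facet is always a facet vector of $A$. By induction on $k$, if $G$ is free with vector $b$, then $G-b$ is the opposite facet and is free with vector $-b$.

\begin{De}\label{D2}
A chain with $k\ge1$ is rigid if $E_j$ is not a free facet of $E_{j-1}$ for $2\le j\le k$. A rigid chain is terminal if all facets of $E_k$ are free; this includes the case when $E_k$ is a vertex.
The last term of a rigid (terminal) chain is called a rigid (terminal) face.
\end{De}

Every facet is a rigid face, and every rigid chain extends to a terminal one. The only rigid faces of a parallelepiped are its facets, whereas all vertices of a hexagon are rigid.

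\begin{Th}\label{T4}
Let $X$ be a twin-free tiling set for a convex body $A\subset\R^n$. Then

a) every rigid face of $A$ has dimension at least $4$,

b) if $A$ has no rigid face of codimension $4$, then $A$ is a direct sum of parallelohedra of dimensions at most $3$, and $X$ is a twin-free tiling set for some parallelepiped.
\end{Th}

Both parts depend on the following property of arbitrary tilings.

\begin{Th}\label{T5}
Let $A=-A$ be a parallelohedron in $\R^n$, and let $A\supset F\supset\dots\supset E$ be a rigid chain, where $F$ is a facet.

a) For every tiling set $X$ of $A$ we have
$$
E+X=E+X+\tau_F.
$$

b) If the chain is terminal and $L=\dir E$, then $E$ is a translate of $A\cap L$, the translates of $E$ by $T\cap L$ tile $\aff E$, and all facet vectors of $E$ are facet vectors of $A$.
\end{Th}

{\bf Remark 1}. If a ridge $G$ is a free facet of $F$, then in the projection of $A$ along $G$ the image of $F$ joins two parallel sides. So this projection is a parallelogram.

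Suppose now that $F$ has a vertex $p$ such that the projections along all ridges $G$ with $p\in G\subset F$ are hexagons.
By induction along a chain from $F$ to $p$, none of its terms after $A$ has a free facet containing $p$. Hence the chain is rigid, and $\tau_F$ is a period of every tiling set of $A$. There is no restriction on $n$ here.

\section{Rigid faces}\label{S5}

The main step is a comparison of two packings, one dimension at a time. It extends to faces of any codimension the examination of dihedral angles at a ridge used in \cite{V} and \cite{McM}.

\begin{Le}\label{L1}
Let $Y$ and $N$ be packing sets for a parallelohedron $A$, and let $O\subset\R^n$ be open. Call a face $E$ of $A$ matched if
$$
(E+Y)\cap O=(E+N)\cap O.
$$
If $E_0\supset\dots\supset E_k$ is a rigid chain and $E_1$ is matched, then $E_k$ and all its non-free facets are matched.
\end{Le}

{\bf Proof}. We use induction on $k$. Put $P=E_{k-1}$ and $E=E_k$. The face $E$ is matched, by assumption if $k=1$ and by the induction hypothesis otherwise.
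Let $G$ be a non-free facet of $E$, and let $\tilde G$ be the other facet of $P$ containing $G$.

Fix $y\in Y$ and a generic point $z$ of $\aff(G+y)$ that lies in $\ri(G+y)\cap O$. We show that $z\in G+N$. This is enough, because $G+N$ is closed and the roles of $Y$ and $N$ can be exchanged.

Near $z$, every face through $z$ is a cylinder along $\dir G$. So we may work in the plane $\aff(P+y)/\dir G$, in a small neighbourhood of the image of $z$.
There $P+y$ is an angle $\a<\pi$, and its sides are the rays $E+y$ and $\tilde G+y$.

As $E$ is matched, there is $y'\in N$ such that $E+y'$ contains the ray $E+y$. If $z$ lies on the relative boundary of $E+y'$, then it lies in the facet with the same outer normal as $G$.
Thus $z\in G+y'$, and we are done. Assume therefore that $z\in\ri(E+y')$. Then $P+y'$ is a half-plane containing the angle $P+y$. We obtain a contradiction in each of two cases.

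{\it The facet $\tilde G$ is not free.} Then $k\ge2$, and $\tilde G$ is matched by the induction hypothesis. Hence the ray $\tilde G+y$ lies in $\tilde G+y''$ for some $y''\in N$.
Its points other than $z$ are relative interior points of $P+y'$ and relative boundary points of $P+y''$. So $y'\ne y''$, and these two translates of $P$ overlap. This contradicts \eqref{dis}.

{\it The facet $\tilde G$ is free, with vector $b$.} The ray opposite to $E+y$ lies in $E+y'$, and therefore in $E+y_1$ for some $y_1\in Y$, $y_1\ne y$.
By \eqref{dis}, $E+y_1$ does not overlap $E+y$. So $E$ has a facet $G'$ parallel and opposite to $G$, and $z\in G'+y_1$.
Let $\b$ be the angle of $P$ at $G'$. The angles $P+y$ and $P+y_1$ lie in one half-plane and do not overlap, hence
\begin{equation}\label{ang}
(\pi-\a)+(\pi-\b)\ge\pi.
\end{equation}
Project $P$ along $\dir G$. We get a convex polygon, and the images of $\tilde G$, $E$, $\tilde G-b$ are three of its sides. The first and the third are parallel.
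When we go from the first side to the third through the second, the boundary turns by exactly $\pi$. By \eqref{ang}, the whole turn takes place at the two ends of the second side.
Therefore the third side follows the second one immediately.

Thus the first and the third sides each have one end on the line of the second side, and they lie in the same half-plane bounded by this line.
The translation that takes the first to the third must take one of these ends to the other. This means that $G'=G-b$. So $G$ is free, contrary to its choice. \bs

\begin{Le}\label{L2}
Let $X$ be a packing set for a parallelohedron $A$, and let $A+X$ contain an open set $O$. Then for every rigid chain $A\supset F\supset\dots\supset E$
$$
(E+X)\cap O=(E+X-\tau_F)\cap O.
$$
\end{Le}

{\bf Proof}. Take $x\in X$ and a generic point $z\in(F+x)\cap O$. The points just beyond $F+x$ are covered, so $z$ belongs to another tile $A+x'$.
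By genericity $z$ lies in a facet of this tile parallel to $F$, and this facet must be $F-\tau_F+x'$. The same argument applies with $F$ and $F-\tau_F$ exchanged.
So $F$ is matched for the packing sets $Y=X$ and $N=X-\tau_F$, and Lemma \ref{L1} applies. \bs
\medskip

{\bf Proof of Theorem \ref{T5}}. Part a) is Lemma \ref{L2} with $O=\R^n$.

In part b) we may assume that $\dim E\ge1$. By \eqref{dis}, the sets $E+t$, $t\in T\cap L$, do not overlap. Each facet $G$ of $E$ is free, with a vector $b\in T\cap L$, and $E+b$ adjoins $E$ along the whole of $G$.
Hence the boundary of the closed set $E+(T\cap L)$ in $\aff E$ lies in a locally finite union of faces of codimension at least two. Such a union does not separate $\aff E$, so $E+(T\cap L)=\aff E$.
Thus $E$ is a parallelohedron. Its facet vectors are the vectors $b$, which are facet vectors of $A$.

In particular, $E$ is centrally symmetric, and so $\frac12(E-E)$ is a translate of $E$. This translate lies in $A\cap L$, since $A=-A$.
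On the other hand, $T\cap L$ is a packing set for $A\cap L$, because $\ri(A\cap L)\subset\inte A$. So the volume of $A\cap L$ does not exceed that of $E$, and $A\cap L=\frac12(E-E)$. \bs
\medskip

We shall recognize direct sums by a familiar observation.

\begin{Pro}\label{P2}
If all nonempty sections of a convex body $A$ by translates of a subspace $L$ are translates of one set $Q\subset L$, then $A=Q\oplus A'$ for some $A'$.
\end{Pro}

{\bf Proof}. Let $B$ be the image of $A$ in $\R^n/L$, and write the section over $y\in B$ as $Q+c(y)$. By convexity, the section over $\l y+(1-\l)y'$ contains $Q+\l c(y)+(1-\l)c(y')$, and hence equals it.
So $c$ is affine, and we take $A'=c(B)$. \bs

\begin{Le}\label{L3}
A parallelohedron with no rigid face of codimension $4$ is a direct sum of parallelohedra of dimensions at most $3$.
\end{Le}

{\bf Proof}. Let $A=-A$ be such a parallelohedron. Then every rigid chain with $k=3$ is terminal.

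{\it Step 1. If $A\supset F\supset G$ is a rigid chain ending at a ridge, then either all facets of $G$ are free, or $G$ has exactly two non-free facets and they are parallel.}

Suppose that $H$ and $H'$ are non-parallel non-free facets of $G$. Both are terminal. They have no common facet, since by Definition \ref{D1} a common facet would not be free in $H$.
Choose a point $z$ of the flat $\aff H\cap\aff H'$ that is generic for the tiling $A+T$.

By Theorem \ref{T5} b), $z\in H+t$ for some $t\in T\cap\dir H$. If $z\in\ri(H+t)$, then $G+t$ contains a small half-ball in $\aff G$, centred at $z$ and bounded by $\aff H$.
Otherwise, by genericity, $z\in\ri(R+t)$ for a facet $R$ of $H$. This facet is free, with some vector $b\in\dir H$. The polytopes $G$ and $G+b$ lie on the same side of $\aff H$, and on opposite sides of their common facet $\tilde R$.
So in this case the half-ball is covered by $G+t$ and $G+t+b$. In both cases it is covered by translates $G+s$, $s\in T$, with $z\in H+s$.

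The same holds for $H'$, and the two half-balls overlap. By \eqref{dis}, some $s$ occurs for both of them. Then $z\in(H\cap H')+s$, and genericity gives $\dim(H\cap H')=\dim G-2$.
So $H$ and $H'$ have a common facet, a contradiction.

Thus all non-free facets of $G$ are parallel. The outer unit normals of the facets of $G$, weighted by the volumes of these facets, add up to zero, and the free facets cancel in pairs.
So $G$ cannot have exactly one non-free facet. This completes Step 1.

{\it Step 2. Splitting off a summand.} Take a terminal face $E$; its codimension $k$ satisfies $1\le k\le3$. If $E$ is a vertex, then $\dim A\le3$ and there is nothing to prove.
Otherwise put $L=\dir E$ and $Q=A\cap L$. Let $B$ be the image of $A$ in $\R^n/L$, and let $A_y$ be the section of $A$ over $y\in B$.
By Theorem \ref{T5} b), for one vertex of $B$ the section, namely $E$, is a translate of $Q$.

Let $[y,y']$ be an edge of $B$ such that $A_y$ is a translate of $Q$. The preimage of this edge is a face $G$ of $A$ of codimension $k-1$, and $A_y$, $A_{y'}$ are opposite faces of $G$, the first of them a facet.
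We check that $A_{y'}$ is a translate of $Q$ too.

Since $Q=-Q$, this is clear when $G$ is centrally symmetric. That covers the cases in which $G$ is $A$ itself or a facet. Let $G$ be a ridge, and choose a facet $F\supset G$.
If $G$ is free in $F$, then the opposite facet of $F$ is both a translate of $G$ and a translate of $-G$. So $G$ is again centrally symmetric.

There remains the case when the chain $A\supset F\supset G$ is rigid. If $A_y$ is a free facet of $G$, then $A_{y'}$ is its translate.
If not, then by Step 1 the face $A_{y'}$ is a non-free facet of $G$ parallel to $L$. It is terminal, and by Theorem \ref{T5} b) it is a translate of $Q$.

The graph of $B$ is connected, so the sections over all vertices of $B$ are translates of $Q$. By convexity, every section $A_y$ contains a translate $Q+c$.
For $x\in A_y$ we have
$$
\tfrac12(x-c-Q)\subset\tfrac12(A-A)\cap L=Q,
$$
that is, $x-c+Q\subset Q+Q$. Comparing support functions, we get $x-c\in Q$. Thus $A_y=Q+c$, and Proposition \ref{P2} gives $A=Q\oplus A'$ with $\dim A'=k\le3$.

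Adding $A'$ to all terms of a rigid chain in $Q$ produces a rigid chain in $A$. Hence $Q$ has no rigid face of codimension $4$, and we finish by induction on the dimension. \bs

\section{Twin-free packings in dimensions at most three}\label{S6}

In this section $Q\subset\R^m$ is a parallelohedron, and $1\le m\le3$.

\begin{Pro}\label{P3}
If $Q$ is indecomposable, then

i) every vertex of $Q$ ends a rigid chain, and every facet of $Q$ is the term $E_1$ of a rigid chain ending at a vertex,

ii) if $v\ne0$ and $Q+v$ overlaps $Q$, then some vertex of $Q+v$ lies in $\inte Q$,

iii) every tiling set for $Q$ is a translate of the lattice generated by its facet vectors.
\end{Pro}

{\bf Proof}. Let $E$ be a face with $0<\dim E<m$. We claim that no section of $Q$ by a translate of $\dir E$ through an interior point is contained in a translate of $E$.
The zonotope $Q$ has $E$ as a Minkowski summand, so each of its nonempty sections parallel to $E$ contains a translate of $E$.
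By the Brunn--Minkowski inequality, the volume of the section to the power $1/\dim E$ is a concave function. If the claim failed, this function would attain its minimum at an interior point, and so would be constant.
All sections would then be translates of $E$, and $Q$ would be decomposable by Proposition \ref{P2}.

i) The case $m=1$ is trivial. Let $m\ge2$. If an end of an edge were free, the edge would be a translate of $[-b/2,b/2]$ for a facet vector $b$.
The section of $Q$ by the line through its centre parallel to $b$ is also such a translate, which contradicts the claim. So ends of edges are never free. This settles the case $m=2$.

For $m=3$, Remark 1 and Proposition \ref{P1} ii) show that all edges that are free in some facet have the same direction. Hence each vertex belongs to an edge of another direction, and each facet contains such an edge.

ii) The boundary of $Q+v$ meets $\inte Q$. Let $E+v$ be a face of least dimension that meets $\inte Q$. The convex set $\inte Q\cap\aff(E+v)$ misses the relative boundary of $E+v$, and so lies in $E+v$.
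By the claim, $\dim E=0$.

iii) By i) and Theorem \ref{T5} a), every facet vector is a period of every tiling set. A single coset of the lattice is already a tiling set. \bs
\medskip

If $N$ is a packing set for $Q$ and $Q+y\subset Q+N$, we call $v\in N$ a {\it piece} of $Q+y$ when $Q+v$ overlaps $Q+y$.
The configuration \eqref{five} in the next lemma is well known in the theory of cube tilings (see \cite{Ki}). We include its derivation, since our packings need not extend to tilings.

\begin{Le}\label{L4}
Let $N$ be a packing set for $Q$, let $y\notin N$, and let $Q+y\subset Q+N$. If no two pieces of $Q+y$ are twins, then $m=3$ and $Q$ is a parallelepiped.
In coordinates with $Q=[0,1]^3$ the pieces are
\begin{equation}\label{five}
(\a_1,\a_2,\a_3),\quad(\b_1,\b_2,\b_3),\quad(y_1,\b_2,\a_3),\quad(\a_1,y_2,\b_3),\quad(\b_1,\a_2,y_3),
\end{equation}
where $|\a_i-\b_i|=1$ and $y_i$ lies strictly between $\a_i$ and $\b_i$.
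\end{Le}

{\bf Proof}. Assume that $y=0$. There are three possibilities for $Q$.

{\it The body $Q$ is indecomposable.} Take a piece $v$. By Proposition \ref{P3}, there is a rigid chain $Q\supset F\supset\dots\supset\{p\}$ with $p+v\in\inte Q$.
Lemma \ref{L2} with $O=\inte Q$ gives $v+\tau_F\in N$. The corresponding tile contains $p+v$, so $v+\tau_F$ is a piece. We have found twin pieces.

{\it We have $Q=Q_1\times[0,1]$, where $Q_1$ is a segment or a hexagon.} Write the points of $\R^m$ as $(v_1,s)$. If all pieces have $v_1=0$, there are two of them and they are twins.
Otherwise take a piece with $v_1\ne0$, and a rigid chain $Q_1\supset F\supset\dots\supset\{p\}$ with $p+v_1\in\inte Q_1$. For almost all $h\in(0,1)$,
$$
N_h=\{u:\ (u,s)\in N\ \mbox{for some}\ s\in(h-1,h)\}
$$
is a packing set for $Q_1$ whose tiles cover $Q_1$. By Lemma \ref{L2}, $v_1\in N_h$ if and only if $v_1+\tau_F\in N_h$.

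Consider the two columns formed by the pieces $(v_1,s)$ and by the pieces $(v_1+\tau_F,s)$. By what we have just shown, their intervals $[s,s+1]$ cover the same nonempty part of $[0,1]$.
If this part has a boundary point in $(0,1)$, then the same $s$ occurs in both columns, and we get twins.
If it is the whole of $[0,1]$, then either one column consists of two twins, or $s=0$ occurs in both columns. So there are twin pieces in all cases.

{\it We have $Q=[0,1]^3$.} For a piece $v$ put $I_i(v)=[0,1]\cap[v_i,v_i+1]$. This interval determines $v_i$. A generic line parallel to an axis meets at most two tiles inside $Q$. Hence, for distinct pieces $v$ and $v'$,
\begin{equation}\label{line}
\mbox{if $I_j(v)$ overlaps $I_j(v')$ for both $j\ne i$, then $|v_i-v_i'|=1$.}
\end{equation}
Let $(i,j,k)$ be a permutation of $(1,2,3)$. Say that $v'$ {\it projects beyond} $v$ with type $(i,j,k)$ if $|v'_i-v_i|=1$, $v'_j=v_j$, and an end of $I_k(v)$ is an interior point of $I_k(v')$.

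Such a pair exists. Indeed, some generic plane parallel to a facet cuts $Q$ in a square that is not covered by one tile.
By the previous case, two of the squares in this section are twins. The corresponding pieces are not twins, so their intervals in the remaining coordinate overlap and are different.

Permuting and reflecting the axes, we may assume that the type is $(1,2,3)$ and that $I_1(v)=[0,a]$, $I_3(v)=[0,h]$, where $0<a<1$ and $h$ is interior to $I_3(v')$.
Consider the pieces that cover a part of positive area of the rectangle $I_1(v)\times I_2(v)\times\{h\}$ from above. Each has third coordinate $h$.
By \eqref{line}, applied to this piece and $v'$, each has first coordinate $v_1$. Two of them would be twins, again by \eqref{line}.
So there is only one such piece $u$, and $I_2(u)\supset I_2(v)$. The inclusion is strict, because $u$ and $v$ are not twins.
After a reflection of the second axis we have $I_2(v)=[0,b]$, where $b$ is interior to $I_2(u)$.

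Thus $u$ projects beyond $v$ with type $(3,1,2)$. The same reasoning now gives a piece $v''$ with $v''_2=b$ and $v''_3=v_3$, such that $a$ is interior to $I_1(v'')$.
The tiles of $v,v',u,v''$ fill seven of the eight octants at the point $(a,b,h)$. The remaining octant forces the piece $w=(a,b,h)$.

Suppose that $I_3(v')=[0,h']$ with $h'<1$. Take the piece whose tile contains $(a+\e,b-\e,h'+\e)$ for small $\e>0$. Its third coordinate is $h'$.
Comparing it by \eqref{line} with $u$ and with $w$, we find that its first two coordinates are $a$ and $b-1$. So it is a twin of $v'$, which is impossible.
Hence $v'_3=0$, and by cyclic symmetry $u_2=0$ and $v''_1=0$. We have obtained the pieces
$$
(a-1,b-1,h-1),\quad(a,b,h),\quad(0,b,h-1),\quad(a-1,0,h),\quad(a,b-1,0),
$$
and their tiles cover $Q$. This is a configuration of the form \eqref{five}, and that form is preserved by permutations and reflections of the axes. \bs
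\medskip

We say that a packing set for $[0,1]^3$ has a {\it short gap} if some line parallel to an axis passes through the interiors of two tiles, and the distance between these tiles along the line belongs to $(0,1)$.
For a parallelepiped we use the same term in affine coordinates.

\begin{Le}\label{L5}
Let $Y$ and $N$ be nonempty disjoint twin-free packing sets for $Q$ with $Q+Y=Q+N$. Then $Q$ is a three-dimensional parallelepiped, and $Y$ has a short gap.
\end{Le}

{\bf Proof}. Lemma \ref{L4} applies to each tile of either packing. So we may assume that $Q=[0,1]^3$, that $0\in Y$, and, after reflections, that $N$ contains
$$
w=(a,b,h),\qquad u=(a-1,0,h),\qquad 0<a,b,h<1.
$$
The point $0$ is a piece of $Q+u$ and agrees with $u$ in the second coordinate. So it is the fourth point of the list \eqref{five} for $u$. The first and the third points of that list give
\begin{equation}\label{two}
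(0,\eta,1)\in Y,\qquad(a-1,\eta',1)\in Y,\qquad\mbox{with}\quad|\eta|<1,\ |\eta'|<1.
\end{equation}
The point $0$ is also a piece of $Q+w$, and agrees with $w$ in no coordinate. So in the list \eqref{five} for $w$ the first two points are $0$ and $(1,1,1)$, in some order.
If $0$ is the second point, then $(a,0,1)\in Y$. This is impossible, since its tile overlaps that of $(0,\eta,1)$.
Hence $0$ is the first point, and $(1,0,h)\in Y$.

Some line parallel to the first axis passes through the interiors of the tiles of $(a-1,\eta',1)$ and $(1,0,h)$. The distance between them along this line is $1-a$. \bs
\medskip

{\bf Remark 2}. Pairs as in Lemma \ref{L5} do exist. Take $Q=[0,2]^3$, let $\Lambda$ be the lattice with basis $(2,-1,-1)$, $(1,1,-2)$, $(2,2,2)$, and put
$$
Y=\Lambda\cup(\Lambda+(2,0,1)),\qquad N=Y+(1,1,1).
$$
Each tile of one packing is covered by five tiles of the other, as in \eqref{five}. So short gaps will have to be excluded by means of the surrounding tiling.

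\section{Proofs of the main theorems}\label{S7}

{\bf Proof of Theorem \ref{T4}}. By Proposition \ref{P1} i), we may assume that $A$ is a polytope and $A=-A$.

a) Suppose that $A$ has a rigid face of dimension at most $3$. Extend its chain to a terminal chain $A\supset F\supset\dots\supset E$, and put $L=\dir E$. We may assume that $0\in X$. Set
$$
Y=X\cap L,\qquad N=(X-\tau_F)\cap L.
$$
By Theorem \ref{T5} a), $E+X=E+X-\tau_F$. Intersecting both sides with $\aff E$, we get
$$
E+Y=E+N.
$$
In particular, both sets are nonempty. They are disjoint, because $X$ is twin-free. This already excludes $L=\{0\}$.
By \eqref{dis}, $Y$ and $N$ are packing sets for $E$. By Theorem \ref{T5} b), $E$ is a parallelohedron, and twins for $E$ would be twins for $A$. So $Y$ and $N$ are twin-free.

By Lemma \ref{L5}, $E$ is a parallelepiped and $Y$ has a short gap. This means that there are $y,y_1\in Y$, a facet $G$ of $E$ with facet vector $b$, a point $z\in\ri(G+y)$, and $s\in(0,1)$ such that
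\begin{equation}\label{gap}
z\notin E+y_1,\qquad z+sb\in\ri(E+y_1).
\end{equation}
The vector $b$ is the facet vector of a facet $F_b$ of $A$, and $G\subset A\cap(A+b)=F_b$. Take any point $z'\in\ri(F_b+y)$ close to $z$.

By Theorem \ref{T5} a), applied to the chain $A\supset F_b$, we have $z'\in F_b-b+x$ for some $x\in X$. Both $z'$ and $z'+b$ lie in $A+x$, hence
\begin{equation}\label{in}
z'+sb\in A+x.
\end{equation}
Let $C$ be the intersection of those facet half-spaces of $A+y$ whose boundaries contain $E+y$. This set is invariant under translations by $L$.
Since $y_1-y\in L$, it coincides with $A+y_1$ near every point of $\ri(E+y_1)$. For small $\e>0$ we have $z'-\e b\in\inte(A+y)\subset\inte C$. As $b\in L$, it follows that $z'+sb\in\inte C$.
By \eqref{gap}, if $z'$ is close enough to $z$, then $z'+sb\in\inte(A+y_1)$.

Together with \eqref{in}, this gives $x=y_1$, and so $z'\in A+y_1$. Letting $z'\to z$, we obtain
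$$
z\in(A+y_1)\cap\aff(E+y_1)=E+y_1,
$$
in contradiction with \eqref{gap}.

b) By Lemma \ref{L3}, $A=A_1\oplus\dots\oplus A_r$, where the $A_i$ are parallelohedra of dimensions at most $3$. We may take them indecomposable.
Let $T_i$ be the lattice generated by the facet vectors of $A_i$. By Proposition \ref{P1} ii), $T_i$ has a basis of facet vectors. Let $P_i$ be the parallelepiped spanned by this basis.

We replace the summands one at a time, as in Keller's method of shifting columns of cubes \cite{Ke}, \cite{P}. Write $A=A_1\oplus A'$, and correspondingly $x=(x_1,x')$. For almost all $z\in\aff A'$, the set
$$
\{x_1:\ (x_1,x')\in X,\ z\in A'+x'\}
$$
is a tiling set for $A_1$, and each of its points comes from just one element of $X$. By Proposition \ref{P3} iii), it is a translate of $T_1$, and so it is also a tiling set for $P_1$.
By Fubini's theorem, $X$ is a tiling set for $P_1\oplus A'$.

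After $r$ such steps we see that $X$ is a tiling set for the parallelepiped $P_1\oplus\dots\oplus P_r$. All facet vectors of this parallelepiped are facet vectors of $A$. So $X$ remains twin-free. \bs
\medskip

{\bf Proof of Theorem \ref{T3}}. Suppose that a convex body $A\subset\R^n$, $n\le7$, has a twin-free tiling set $X$. A face of codimension $4$ has dimension at most $3$, and by Theorem \ref{T4} a) it is not rigid.
By Theorem \ref{T4} b), $X$ is a twin-free tiling set for a parallelepiped in $\R^n$. This contradicts Theorem \ref{T2}. \bs

\end{document}
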